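\documentclass[11pt,letterpaper]{article}
\usepackage{times,fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bids}{\mathbf{b}}
\newcommand{\bidsmi}{\mathbf{b}_{-i}}
\newcommand{\vals}{\mathbf{v}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SW}{\mathit{SW}}
\newcommand{\OPT}{\mathit{OPT}}
\newcommand{\Rev}{\mathit{Rev}}

\title{Tight Social Welfare Bounds for GSP at Equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the worst-case efficiency of the Generalized Second Price auction when values may be correlated and agents do not overbid. The Bayesian Price of Anarchy is exactly $e/(e-1)\approx 1.582$. It was previously known to lie between $1.259$ and $2.927$. The upper bound also holds with uncertain quality factors and in the presence of byzantine agents.

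For coarse correlated equilibria, and hence for regret-minimizing agents, the answer is strictly larger. We determine it exactly as well: it is a constant close to $1.763$.

Finally, we show that independence helps. When values are independent, the Bayesian Price of Anarchy is at most $25/16=1.5625$.
\end{abstract}

\section{Introduction}

Search engines sell ranked advertising slots through the Generalized Second Price auction (GSP). Advertisers are sorted by bid, and each pays per click the bid ranked just below her own. Since truthful bidding need not be optimal, a slot can go to the wrong advertiser at equilibrium. \emph{How much welfare can be lost in this way?}

We study this question under two models of behaviour. In the first, agents are uncertain about each other's values and play a Bayes-Nash equilibrium (BNE). The worst ratio of optimal to equilibrium welfare is the Bayesian Price of Anarchy. In the second, the auction is repeated and agents merely have vanishing regret. The corresponding ratio is the Price of Total Anarchy.

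For independent values, Lucier and Paes Leme \cite{LPL10} bounded the Bayesian Price of Anarchy by $2(1-1/e)^{-1}\approx3.164$. Their argument charges the loss of each agent to the bid in her optimal slot. The factor $2$ arises because these bids are then charged to the welfare. One would like to charge them to the revenue, as in a first-price auction, but in GSP nobody pays the highest bid. We avoid this obstacle with a deviation that only ever \emph{raises} an agent's bid. A winner then keeps her slot or a better one, and her deviation utility plus her equilibrium payment covers her own bid.

\paragraph{Results}
Our main result is that the Bayesian Price of Anarchy of GSP, over all joint distributions of values, is exactly $e/(e-1)$ (Theorem~\ref{thm:bne}). The lower bound uses a few auxiliary agents to make GSP behave like a first-price auction for everyone else.

A deviation that depends on the current bid is not available at a coarse correlated equilibrium, and this difference is real. The worst ratio over such equilibria, which is also the Price of Total Anarchy, is exactly $1/\rho\approx1.763$ for a constant $\rho$ defined in Section~\ref{sec:cce} (Theorem~\ref{thm:cce}).

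Both lower bounds use correlated values. For independent values, the model of \cite{LPL10}, we prove the stronger bound $25/16<e/(e-1)$ (Theorem~\ref{thm:ind}). We do not determine the exact constant for independent or for fixed values. The table compares our results with the best earlier upper bounds, all from \cite{CKKKLPT}. The best earlier lower bound in every row is $1.259$.

\begin{center}
\begin{tabular}{llcc}
Values & Solution concept & Earlier & This paper\\\hline
correlated & Bayes-Nash & $\le2.927$ & $=e/(e-1)$\\
correlated & coarse correlated, no regret & $\le2.927$ & $=1/\rho\approx1.763$\\
independent & Bayes-Nash & $\le2.927$ & $\le25/16$\\
fixed & mixed Nash & $\le2.310$ & $\le25/16$\\
fixed & coarse correlated, no regret & $\le2.310$ & $\le1/\rho$
\end{tabular}
\end{center}

\paragraph{Related work}
The model is that of Edelman, Ostrovsky and Schwarz \cite{EOS} and Varian \cite{Var}. Paes Leme and Tardos \cite{PLT} gave the first constant bound, $8$, on the Bayesian Price of Anarchy. It was lowered to $3.164$ by Lucier and Paes Leme \cite{LPL10,LPL11}, to $3.037$ by Caragiannis et al.\ \cite{CKKK}, and to $2.927$ in the joint paper \cite{CKKKLPT}. The last is the work closest to ours. It allows correlated values, uncertain quality factors and learning agents, and we follow its method of deviations that do not depend on the other agents' values. For pure equilibria with fixed values, the ratio is at most $1.282$ \cite{CKKK} and at least $1.259$ \cite{LPL10}. Kroll, Sch\"afer and Tsikiridis \cite{KST} recently obtained tight bounds for coarse correlated equilibria of GSP when overbidding is excluded only in expectation. They record $1.259$ as the best lower bound for agents who never overbid, the case studied here. The term Price of Total Anarchy is due to Blum et al.\ \cite{BHLR}.

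Several of our ingredients are borrowed. Shading a value by a random factor with density $1/(1-t)$ is standard \cite{CKKKLPT,ST}, and the smoothness framework of Syrgkanis and Tardos \cite{ST} already permits deviations that depend on one's own action. The price distribution in our first lower bound comes from Syrgkanis's tight example for first-price auctions with correlated values \cite{Syr}. For first-price auctions, Feldman, Lucier and Nisan \cite{FLN} separated correlated from coarse equilibria, and Hoy, Taggart and Wang \cite{HTW} and Jin and Lu \cite{JL} showed that independence improves on $e/(e-1)$. Section~\ref{sec:ind} uses the ideas of resampling the opponents' values \cite{CKS} and of bidding a sample of their bids \cite{FFGL}.

\section{Preliminaries}

There are $n$ agents and $n$ slots, and slot $j$ receives $\alpha_j$ clicks, where $\alpha_1\ge\dots\ge\alpha_n\ge0$. Agent $i$ has value $v_i\ge0$ per click and bids $b_i\ge0$. GSP assigns slots in decreasing order of bids, breaking ties by a fixed order of the agents. Let $b_{(j)}$ be the $j$th highest bid, with $b_{(n+1)}=0$. If agent $i$ gets slot $j$, then her price is $p_i=b_{(j+1)}$ and her utility is $u_i(\bids)=\alpha_j(v_i-p_i)$.

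The social welfare $\SW$ is the total value of the clicks received, and the revenue $\Rev$ is the total payment. Thus $\SW=\sum_iu_i+\Rev$. The optimal welfare is $\OPT=\sum_j\alpha_jv_{(j)}$, where $v_{(j)}$ is the $j$th highest value.

As in \cite{PLT,LPL10,CKKKLPT}, we consider only play in which $b_i\le v_i$ always. A bid above $v_i$ is never better than the bid $v_i$, since any slot gained in this way costs at least $v_i$ per click. So to verify an equilibrium it is enough to check deviations to bids of at most $v_i$.

\subsection{Bayesian setting}

The profile $\vals$ is drawn from a known joint distribution with finite mean. A strategy maps an agent's value to a bid, possibly using private randomness. A strategy profile is a \emph{Bayes-Nash equilibrium} if no agent can increase her expected utility by changing her strategy. The \emph{Bayesian Price of Anarchy} is the supremum of $\E[\OPT]/\E[\SW]$ over all instances and all BNE.

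\subsection{Repeated Auctions}

Suppose that bids have the form $b_i(v_i,r)$, where $r$ is shared randomness independent of $\vals$. They form a \emph{coarse correlated equilibrium} if no agent gains in expectation by switching to a strategy that does not depend on $r$.

In the repeated auction, values are drawn afresh in each of $T$ rounds. Play \emph{minimizes regret} if each agent's expected gain from switching to her best fixed strategy in all rounds is $o(T)$. The \emph{Price of Total Anarchy} is the worst limiting ratio of $\E[\OPT]$ to the expected average welfare of such play. Fixed values are a special case.

\subsection{Layers}

We use the standard decomposition of a position auction into multi-unit auctions. \emph{Layer $k$} is GSP with one click in each of the first $k$ slots and none in the others, and a superscript $k$ refers to this layer. Each of $u_i$, $\Rev$ and $\OPT$ is the sum of its layer versions with the nonnegative weights $\alpha_k-\alpha_{k+1}$, where $\alpha_{n+1}=0$.

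Given $\vals$, $\bids$ and $k$, let $W$ be the set of agents in the first $k$ slots, called the \emph{winners}. Let $O$ be a set of $k$ agents with the highest values, and put
\[
x=b_{(k)},\qquad y=b_{(k+1)}.
\]
Then $\Rev^k=\sum_{i\in W}p_i$ and $\OPT^k=\sum_{i\in O}v_i$. We use two facts repeatedly.
\begin{itemize}
\item An agent's price is at most her own bid and at most the highest other bid. In particular, a bid of at most $v_i$ has nonnegative utility in every layer.
\item An agent who changes her bid to more than $x$ wins in layer $k$. For an agent in $W$, a bid of more than $y$ suffices.
\end{itemize}

\section{Bayesian Price of Anarchy}

\begin{theorem}\label{thm:bne}
The Bayesian Price of Anarchy of GSP is exactly $e/(e-1)$.
\end{theorem}

We prove the upper bound here and the lower bound in Section~\ref{sec:ladder}. The first lemma below reduces welfare bounds to a property of single layers. The other two establish that property.

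\begin{lemma}\label{lem:reduce}
Suppose that no agent $i$ gains in expectation by replacing $b_i$ with the random bid $b_i'$, and that for every $k$,
\begin{equation}\label{eq:prop}
\E\Big[\sum_iu_i^k(b_i',\bidsmi)+\Rev^k(\bids)\Big]\ge\gamma\,\E[\OPT^k].
\end{equation}
Then $\E[\SW]\ge\gamma\,\E[\OPT]$.
\end{lemma}

For $0<\kappa\le1-1/e$, let $t$ have density $1/(1-t)$ on $(0,\kappa]$, with its remaining mass $1+\ln(1-\kappa)$ at $0$. The \emph{$\kappa$-raise} of agent $i$ is the bid
\[
b_i'=\max\{b_i,\;tv_i\}.
\]
Write $\bar u_i=\E_t[u_i^k(b_i',\bidsmi)]\ge0$ and $s_i=b_i/v_i$, with $s_i=1$ if $v_i=0$. Define
\[
h_\kappa(s)=\E\big[t\,\one\{t>s\}\big]=\int_{\min\{s,\kappa\}}^{\kappa}\frac{t}{1-t}\,dt .
\]

\begin{lemma}\label{lem:raise}
Fix $\vals$, $\bids$ and $k$. Under the $\kappa$-raise,
\[
\bar u_i\ge\kappa v_i-x\quad\text{for }i\notin W,
\qquad\qquad
\bar u_i+p_i\ge\big(1-h_\kappa(s_i)\big)v_i\quad\text{for }i\in W.
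\]
\end{lemma}

\begin{lemma}\label{lem:main}
For $\kappa=1-1/e$ and all $\vals$, $\bids$ and $k$, we have $\sum_i\bar u_i+\Rev^k\ge(1-1/e)\OPT^k$.
\end{lemma}

At a BNE, an agent can compute her equilibrium bid and then raise it, so the raise is not profitable. Lemmas~\ref{lem:reduce} and~\ref{lem:main} therefore give the upper bound.

\begin{proof}[Proof of Lemma~\ref{lem:reduce}]
We have $\E[\SW]=\E[\sum_iu_i(\bids)+\Rev(\bids)]\ge\E[\sum_iu_i(b_i',\bidsmi)+\Rev(\bids)]$. Now sum \eqref{eq:prop} over $k$ with weights $\alpha_k-\alpha_{k+1}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:raise}]
Let $i\notin W$. We may assume that $\kappa v_i>x$. Whenever $tv_i>x$, she bids $tv_i$, wins, and pays at most $tv_i$. Hence
\[
\bar u_i\ge\int_{x/v_i}^{\kappa}\frac{(1-t)v_i}{1-t}\,dt=\kappa v_i-x .
\]
Now let $i\in W$. If $t\le s_i$, her bid does not change, and her utility plus $p_i$ equals $v_i$. If $t>s_i$, she still wins, and her utility is at least $v_i-tv_i$. Take the expectation over $t$.
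\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
For this $\kappa$ we have $h_\kappa(s)\le h_\kappa(0)=1/e$. So every winner satisfies $\bar u_i+p_i\ge\kappa v_i$. Every winner also satisfies
\[
\bar u_i+p_i\ge b_i\ge x.
\]
Indeed, if $s_i\le\kappa$ then $\kappa v_i\ge b_i$, and if $s_i>\kappa$ then $h_\kappa(s_i)=0$ and $\bar u_i+p_i\ge v_i\ge b_i$. Therefore
\[
\sum_i\bar u_i+\Rev^k\ \ge\ \sum_{i\in W\cap O}\kappa v_i+\sum_{i\in W\setminus O}x+\sum_{i\in O\setminus W}(\kappa v_i-x).
\]
Since $|W\setminus O|=|O\setminus W|$, the right side equals $\kappa\,\OPT^k$.
\end{proof}

\subsection{A matching lower bound}\label{sec:ladder}

Both of our lower bounds use the following construction. Fix integers $K>m\ge1$ and a number $0<\eps\le1/2$. The top slot has one click, the next $K$ \emph{small} slots have $\eps$ clicks each, and all other slots have none. There are $M=K-m$ \emph{main} agents, with values in $[0,1]$, and three kinds of auxiliary agents.
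\begin{itemize}
\item One \emph{cap}, who has value $4$ and bids $2$ when active.
\item For each level $j=1,\dots,m$, a set of $K$ \emph{rungs}, who have value $2$ and bid $j/m$ when active.
\item A set of $K+2$ \emph{fillers}, who have a common value in $[0,1]$ and bid it.
\end{itemize}
An inactive agent has value $0$ and bids $0$. Main agents come first in the tie-breaking order, and fillers come last.

We describe a distribution by giving weights to value profiles, or \emph{states}, and then normalizing. There are two basic kinds of state.
\begin{itemize}
\item In a \emph{ladder state} with \emph{floor} $p\in\{0,1/m,\dots,1\}$, the cap is active and the fillers have value $p$. For each $j$ with $j/m>p$, one uniformly random rung of level $j$ is active. All main agents have the same positive value.
\item In \emph{anchor state} $j\in\{1,\dots,m\}$, the cap and all rungs of level $j$ are active, the fillers have value $j/m$, and everyone else has value $0$.
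\end{itemize}
If the ladder states have total weight $\Lambda$, we give each anchor state weight $\Lambda/K$. In any further states, the cap, rungs and fillers all have value $0$.

\begin{lemma}\label{lem:ladder}
However the main agents bid, provided that they do not overbid, the following hold.
\begin{enumerate}
\item[(a)] No cap, rung or filler gains by changing her strategy.
\item[(b)] In a ladder state with floor $p$, a main agent with value $v$ who bids $w\le v$ has utility at most $\eps(v-z)\one\{p\le z\}$, where $z=\lfloor mw\rfloor/m$. If $p=w=0$, her utility is $\eps v$.
\item[(c)] The anchor states, together with the cap and rungs in ladder states, contribute at most $10m\Lambda$ to the weighted welfare.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) An agent of value $0$ cannot have positive utility. Neither can a filler: to receive clicks she must outrank another filler, and then she pays at least her value. The active cap earns at least $3$ in the top slot, and at most $4\eps\le2$ elsewhere.

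An active rung of level $j$ always holds a small slot, because the cap is above her and at most $K$ agents in all are above her. A higher bid gives either a small slot at a weakly higher price, or the top slot at price $2$. A lower bid saves at most $\eps$ in the ladder states where she is active, and these have total weight at most $\Lambda/K$. But in anchor state $j$, which has weight $\Lambda/K$, it drops her below all fillers and loses $\eps(2-j/m)\ge\eps$.

(b) If $z<p$, then $w<p$ and she is below all fillers. If $z\ge p$, then a rung or filler below her bids exactly $z$, so she pays at least $z$. She is always below the cap. If $p=w=0$, at most $1+m+(M-1)=K$ agents are above her, so she gets a small slot at price $0$.

(c) The contribution is at most $\Lambda(4+2\eps m)+m(\Lambda/K)(4+2\eps K)\le10m\Lambda$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:bne}]
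Take $\eps=1/2$ and $\Lambda=1$, and use only ladder and anchor states. In the ladder states the main agents have value $1$, and the floor is $\lceil mP\rceil/m$, where
\[
\prob[P\le p]=\frac1{e(1-p)}\quad\text{for }0\le p\le1-1/e .
\]
Thus $\prob[P=0]=1/e$ and $\E[P]=1-2/e$.

Let every main agent bid $0$. By Lemma~\ref{lem:ladder}(b), this earns $\eps/e$, and any other bid earns at most $\eps(1-z)\prob[P\le z]\le\eps/e$. Together with part (a), this shows that we have a pure BNE.

The main agents receive clicks only when the floor is $0$. Hence the weighted welfare is at most
\[
\eps K\big(1/e+\E[P]+1/m\big)+10m=\eps K\big(1-1/e+1/m\big)+10m .
\]
The weighted optimum is at least $\eps(K-m)$. Let $K\to\infty$ and then $m\to\infty$.
\end{proof}

\subsection{Byzantine Agents and Quality Factors}\label{sec:robust}

Following \cite{LPL10}, suppose that only the agents in a set $R$ best respond, while the others bid arbitrarily without overbidding. Let $\OPT_R$ be the optimal welfare of $R$ alone. Then
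\[
\E[\SW]\ge(1-1/e)\,\E[\OPT_R].
\]
To see this, let the agents outside $R$ keep their bids in the proof of Lemma~\ref{lem:main}, and let $O$ consist of the $\min\{k,|R|\}$ highest-valued agents of $R$. A winner outside $R$ has $u_i^k+p_i=v_i\ge x$, and $|W\setminus O|\ge|O\setminus W|$. So the proof goes through.

In the model of \cite{CKKKLPT}, agent $i$ also has a random quality factor $q_i$. The auction is then GSP applied to the values $q_iv_i$ and the bids $q_ib_i$. The raise commutes with multiplication by $q_i$, so an agent can perform it without knowing $q_i$. Since Lemma~\ref{lem:main} holds profile by profile, the bound $e/(e-1)$ holds for every joint distribution of values and quality factors. The same reasoning applies to the upper bound of the next section.

\section{Correlated Bids and Price of Total Anarchy}\label{sec:cce}

We begin by defining the constant $\rho$. For $(s_1,s_2)$ in the box $[0.339,0.340]\times[0.579,0.580]$, set
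\begin{gather*}
d=-(1-s_1)\ln(1-s_1),\qquad c=1-d,\qquad \rho=c-ds_2,\qquad s_3=\rho/c,\\
A=\ln\frac{1-s_1}{1-s_2},\qquad B=\ln\frac{1-s_2}{1-s_3}.
\end{gather*}
In this section $s_1,s_2,s_3$ are constants, not bid ratios. Throughout the box,
\begin{equation}\label{eq:ranges}
0.273<d<0.275,\quad 0.566<\rho<0.568,\quad 0.780<s_3<0.782,\quad 0.65<B<0.66 .
\end{equation}
We fix a point of the box at which
\begin{equation}\label{eq:system}
dA+ds_2B=\rho-s_1\qquad\text{and}\qquad A=B-(s_3-s_2).
\end{equation}

To see that such a point exists, put $f=A+s_2B-(\rho-s_1)/d$ and $g=B-(s_3-s_2)-A$. On the box,
\[
\frac{\partial f}{\partial s_2}=1+B>0,\qquad
\frac{\partial g}{\partial s_1}=\frac1{1-s_1}-\big(1+\ln(1-s_1)\big)\Big(\frac1{cd}-\frac{s_2}{c^2}\Big)<1.52-0.58\cdot3.8<0 .
\]
To five decimal places, $(f,g)$ equals $(0.00094,0.00272)$ at $(0.340,0.579)$ and $(-0.00299,-0.00160)$ at $(0.339,0.580)$. So $f$ has opposite signs on the two sides of the box where $s_1$ is constant, and $g$ has opposite signs on the other two sides. By the Poincar\'e--Miranda theorem they have a common zero. Numerically, $s_1\approx0.3397$, $s_2\approx0.5796$ and $\rho\approx0.5671$.

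\begin{theorem}\label{thm:cce}
The supremum of $\E[\OPT]/\E[\SW]$ over coarse correlated equilibria of GSP is exactly $1/\rho\approx1.763$. So is the Price of Total Anarchy.
\end{theorem}

The theorem follows from two lemmas.

\begin{lemma}\label{lem:cceup}
There is a random variable $t\in[0,1]$ such that for all $\vals$, $\bids$ and $k$,
\[
\sum_i\E_t[u_i^k(tv_i,\bidsmi)]+\Rev^k\ge\rho\,\OPT^k .
\]
\end{lemma}

\begin{lemma}\label{lem:ccelow}
There are coarse correlated equilibria with $\E[\SW]/\E[\OPT]$ arbitrarily close to $\rho$.
\end{lemma}

The bid $tv_i$ does not depend on $r$, so Lemmas~\ref{lem:reduce} and~\ref{lem:cceup} give the upper bound for equilibria. In the repeated auction, summing Lemma~\ref{lem:cceup} over layers and rounds shows that the expected total welfare is at least $\rho T\,\E[\OPT]$ minus the sum of the agents' regrets. Conversely, playing a coarse correlated equilibrium with a fresh $r$ in each round leaves no agent with positive regret.

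\begin{proof}[Proof of Lemma~\ref{lem:cceup}]
Define $G(s)=\prob[t>s]$ by
\[
G(s)=\begin{cases}
1+\ln(1-s),&0\le s\le s_1,\\
(c-s)/(1-s),&s_1\le s\le s_2,\\
(\rho-cs)/(1-s),&s_2\le s\le s_3,\\
0,&s\ge s_3.
\end{cases}
\]
This function is continuous and nonincreasing. The density of $t$ on the first three intervals is $1/(1-t)$, $d/(1-t)^2$ and $ds_2/(1-t)^2$, respectively. Put
\[
\psi(s)=(1-s)G(s),\qquad \phi(s)=\E[(1-t)\one\{t>s\}],\qquad J(s)=\E[(t-s)^+].
\]
We claim that for all $s,q\ge0$,
\begin{align}
\psi(s)&\ge\max\{c-s,\ \rho-cs\},\label{eq:psi}\\
\phi(s)&\ge\rho-s,\label{eq:phi}\\
\phi(s)+J(q)&\ge\rho-(s+\rho q)/2.\label{eq:J}
\end{align}

For \eqref{eq:psi}, note that $c-s\ge\rho-cs$ exactly when $s\le s_2$. So for $s\ge s_1$ we have $\psi(s)=\max\{c-s,\rho-cs,0\}$. On $[0,s_1]$, the function $\psi(s)+s=1+(1-s)\ln(1-s)$ decreases to $c$.

For \eqref{eq:phi}, the first equation of \eqref{eq:system} gives $\phi(s_1)=dA+ds_2B=\rho-s_1$. On the first three intervals, $-\phi'(s)$ equals $1$, $d/(1-s)$ and $ds_2/(1-s)$. By \eqref{eq:ranges}, each of these is at most $1$. Hence $\phi(0)=\rho$ and \eqref{eq:phi} follows.

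For \eqref{eq:J}, the function $\phi(s)+s/2$ is concave on each of the first three intervals and increasing on the last. Its values at $0,s_1,s_2,s_3$ are $\rho$, $\rho-s_1/2$, $ds_2B+s_2/2$ and $s_3/2$, and all of these exceed $0.39$. The function $J(q)+\rho q/2$ is convex with derivative $\rho/2-G(q)$. Since $G(s_2)>\rho/2$, its minimum is at $q=\rho/(2c-\rho)\in[s_2,s_3]$, where it equals
\[
\frac\rho2-ds_2\ln\frac{2c}{2c-\rho}>0.2 .
\]
As $0.39+0.2>\rho$, this proves \eqref{eq:J}.

Now write $U_i=\E_t[u_i^k(tv_i,\bidsmi)]\ge0$. The lower bounds on $U_i$ below are trivial if $v_i=0$.

\emph{Case (i): $k=1$.} Here $\Rev^1=y$. Let $j$ be the winner. She wins at price $y$ whenever $tv_j>y$, so $U_j\ge v_j\psi(y/v_j)\ge cv_j-y$ by \eqref{eq:psi}. If $O=\{j\}$ we are done, since $c\ge\rho$. Otherwise $O=\{i\}$ with $i\ne j$, and $U_i\ge v_i\psi(x/v_i)\ge\rho v_i-cx$. Since $v_j\ge x$, we get $U_i+U_j+y\ge\rho v_i$.

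\emph{Case (ii): $k\ge2$.} Here $\Rev^k\ge(k-1)x+y$. By \eqref{eq:phi}, every agent has $U_i\ge v_i\phi(x/v_i)\ge\rho v_i-x$, and likewise every winner has $U_i\ge\rho v_i-y$. If $O$ contains a winner, summing these bounds over $O$ finishes the proof.

Suppose then that $O\cap W=\emptyset$, and let $z=b_{(1)}$. Whenever $tv_i>x$, agent $i$ wins and pays at most $\min\{tv_i,z\}$. Thus, by \eqref{eq:J},
\[
U_i\ge v_i\big(\phi(x/v_i)+J(z/v_i)\big)\ge\rho v_i-(x+\rho z)/2 .
\]
Use this bound for two members of $O$, and the bound $\rho v_i-x$ for the other $k-2$. This gives
\[
\sum_{i\in O}U_i\ge\rho\,\OPT^k-(k-1)x-\rho z.
\]
The agent in the top slot is not in $O$, and she contributes at least $\rho z-y$. Adding $\Rev^k$ completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ccelow}]
The instance mixes ladder states, which act as first-price auctions, with second-price contests for the top slot. A main agent cannot tell from her value which of the two she is in.

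\emph{The instance.} Fix small $\theta,\eta>0$ and an integer $N$. Use the construction of Section~\ref{sec:ladder}, with the $M$ main agents split into at least two groups of size $N$. Add one more agent, the \emph{setter}, who bids her value and has value $0$ in ladder and anchor states.

The shared randomness $r$ is uniform on $\{1,\dots,N\}$. The $r$th member of each group is \emph{called} and bids her value. All other main agents bid $0$.

Each \emph{scale} $v\in[\eta,1]$ has weight $v^{-2}\,dv$. At scale $v$ there are two kinds of states, whose weights below are multiplied by this factor.
\begin{itemize}
\item \emph{Ladder states}, of total weight $1/(\eps M)$. The main agents have value $v$. Draw $\tau\in[0,s_1]$ with distribution function $F(t)=(1-s_1)/(1-\min\{t,s_1\})$, which has an atom of mass $1-s_1$ at $0$. On a part of this atom of mass $1-s_2+\theta$, the floor is $0$. In all other cases, the floor is the least multiple of $1/m$ strictly above $\tau v$.
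\item \emph{Contest states}, of total weight $A$. The members of one uniformly random group have value $v$. Independently draw $\lambda\in[s_1,s_2]$ with density $1/(A(1-\lambda))$ and $\mu\in[s_2,s_3]$ with density $\mu/(A(1-\mu))$. The latter is a probability density by the second equation of \eqref{eq:system}. The setter has value $\lambda v$. If $v/\mu\le1$, a uniformly random main agent outside the group, the \emph{outsider}, has value $v/\mu$. Everyone else has value $0$.
\end{itemize}
Anchor states are added as before, with $\Lambda\le1/(\eps M\eta)$.

\emph{Equilibrium.} Lemma~\ref{lem:ladder}(a) covers the cap, rungs and fillers. In a contest, the setter holds a small slot at price $0$, and the top slot would cost more than her value. So she cannot gain either.

Fix a main agent and a value $v\in[\eta,1]$ for her. We measure weights in units of $v^{-2}dv/M$ and utilities in units of $v$. She has three possible roles.
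\begin{itemize}
\item She is in a ladder state with weight $1/\eps$.
\item She is a member of the chosen group in a contest with weight $NA$. She is called in a $1/N$ fraction of these cases, so she is called and faces the setter's bid $\lambda v$ with weight $d\lambda/(1-\lambda)$.
\item She is the outsider in a contest of scale $\mu v$, and faces the bid $\mu v$, with weight at most $d\mu/(1-\mu)$. Indeed, the change of scale turns the weight $\frac{\mu\,d\mu}{1-\mu}(\mu v)^{-2}\,d(\mu v)$ into $\frac{d\mu}{1-\mu}v^{-2}dv$. Scales $\mu v<\eta$ do not occur, which only lowers the weight.
\end{itemize}
Under the prescribed play, she earns at least $(1-1/N)(1-s_2+\theta)$ from ladder states with floor $0$ in which she is not called. She earns at least $(1-1/N)(s_2-s_1)$ from contests in which she is a called group member and no outsider is called. Her utility is therefore at least
\begin{equation}\label{eq:equtil}
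(1-1/N)(1-s_1+\theta).
\end{equation}

Suppose instead that she always bids $tv$, where $t\le1$. By Lemma~\ref{lem:ladder}(b), the ladder states yield at most $(1-t)F(t)+1/(m\eta)$. The small slots in contests yield at most $\eps(NA+B)$. As an uncalled group member she faces the bid $v$, so the top slot yields nothing. As a called member or as the outsider, the top slot yields at most
\[
\int_{s_1}^{s_3}\one\{s\le t\}\,(1-s)\,\frac{ds}{1-s}=\big(\min\{t,s_3\}-s_1\big)^+
\]
in total. For every $t$ we have $(1-t)F(t)+(\min\{t,s_3\}-s_1)^+\le1-s_1$. So the deviation earns at most
\[
1-s_1+1/(m\eta)+\eps(NA+B).
\]
This is less than \eqref{eq:equtil} when $N$ is large in terms of $\theta$, and $\eps$ and $1/m$ are small in terms of $\theta$, $\eta$ and $N$. For such parameters the play is a coarse correlated equilibrium.

\emph{Welfare.} Let $L=\int_\eta^1v\cdot v^{-2}dv=\ln(1/\eta)$, and note that $\E[\tau]=s_1-d$. In a ladder state with positive floor, only called main agents can receive clicks. In a contest, the top slot goes to an agent of value $v$ unless the outsider is called, and at most $N+2$ agents have positive values, each at most $2v$. By Lemma~\ref{lem:ladder}(c), the weighted welfare is at most
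\[
L\Big[1-s_2+\theta+\frac1N+\frac KM\Big(s_1-d+\frac1{m\eta}\Big)+A\Big(1+\frac1N+2\eps(N+2)\Big)\Big]+\frac{10m}{\eps M\eta}.
\]
The ladder states contribute at least $L$ to the weighted optimum. At every scale $v\le s_2$ the outsider is present, and $A\,\E[1/\mu]=B$. So the contests contribute at least $B\ln(s_2/\eta)$.

Let $K\to\infty$, then $\eps\to0$ and $m\to\infty$, then $N\to\infty$, and finally $\theta,\eta\to0$. The resulting upper bound on $\E[\SW]/\E[\OPT]$ tends to
\[
\frac{1-s_2+s_1-d+A}{1+B}.
\]
Using the two equations of \eqref{eq:system} in turn, the numerator equals
\[
c-s_2+\rho+cA-ds_2B=\rho+(c-ds_2-cs_3)+(c-ds_2)B=\rho(1+B).
\]
Hence the limit is $\rho$.
\end{proof}

\section{Towards a Tight Bound for Independent Values}\label{sec:ind}

The example of Section~\ref{sec:ladder} needs many agents to change their values together. We now show that no example with independent values can match it.

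\begin{theorem}\label{thm:ind}
If the values are independent, every BNE of GSP satisfies $\E[\SW]\ge\frac{16}{25}\E[\OPT]$.
\end{theorem}

The pairs $(v_i,b_i)$ are now independent across agents. Call agent $i$ \emph{timid} if $b_i<\frac45v_i$, and \emph{bold} otherwise. Let $\tilde v_i=v_i\one\{i\text{ is timid}\}$. Timid agents will mix the raise with a second deviation, which imitates the equilibrium bids.

\begin{lemma}\label{lem:sample}
For every $\eps>0$ there are bids $w_i\le v_i$, each depending only on $(v_i,b_i)$ and private randomness, such that for every $k$,
\[
\E\sum_{i\text{ timid}}u_i^k(w_i,\bidsmi)\ \ge\ \frac{18}{25}\,\E\sum_{j\le k}\tilde v_{(j)}-\E\sum_{j\le k}b_{(j)}-k\eps .
\]
\end{lemma}

\begin{proof}
Agent $i$ draws an independent copy of $\tilde{\vals}_{-i}$ and finds the rank $j$ of $\tilde v_i$ in the resulting profile, breaking ties by index. She also draws an independent copy $\bids''$ of the whole bid profile. She bids $w_i=v_i$ if $j=1$, and $w_i=\min\{v_i,b''_{(j)}+\eps\}$ otherwise.

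By independence, no agent's expected deviation utility changes if we take her own pair $(v_i,b_i)$ and her sampled values from one common copy $(\vals',\bids')$ of $(\vals,\bids)$. We take this copy, a common $\bids''$, and the opposing bids $\bids$ to be mutually independent. Each rank now belongs to exactly one agent.

The agent of rank $1$ contributes at least $\tilde v'_{(1)}-b_{(1)}$. The agent of rank $j$, for $2\le j\le k$, contributes at least
\[
\tilde v'_{(j)}\one\{b''_{(j)}\ge b_{(k)}\}-b''_{(j)}-\eps .
\]
Indeed, when this expression is positive she is timid, bids $b''_{(j)}+\eps>b_{(k)}$, and wins. All other contributions are nonnegative. So the left side of the lemma is at least
\[
\sum_{j\le k}q_j\,\E[\tilde v_{(j)}]-\E\sum_{j\le k}b_{(j)}-k\eps,
\]
where $q_1=1$ and $q_j=\prob[b''_{(j)}\ge b_{(k)}]$ for $j\ge2$. Both $q_j$ and $\E[\tilde v_{(j)}]$ are nonincreasing in $j$. By Chebyshev's sum inequality, it remains to show that $\frac1k\sum_{j\le k}q_j\ge18/25$.

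Generate $\bids$ and $\bids''$ as follows. Draw two independent bids for each agent, sort all $2n$ numbers in decreasing order, and then toss a fair coin for each agent to decide which of her two bids belongs to $\bids''$. Condition on the sorted list, and consider its first $\ell=j+k-1$ entries. If at least $j$ of them belong to $\bids''$, then at most $k-1$ belong to $\bids$, and so $b''_{(j)}\ge b_{(k)}$.

Among these entries, the number from $\bids''$ minus the number from $\bids$ is a sum $S_m$ of $m$ independent fair signs. Here $m$ counts the agents who appear exactly once, so $m\le\ell$ and $m\equiv\ell\pmod2$. Hence, conditionally, $b''_{(j)}<b_{(k)}$ has probability at most $\prob[S_m\le-a]$, where $a=k-j+1\ge1$ has the same parity as $\ell$. Moreover,
\[
\prob[S_{m+2}\le-a]-\prob[S_m\le-a]=\tfrac14\big(\prob[S_m=2-a]-\prob[S_m=-a]\big)\ge0 .
\]
It follows that $1-q_j\le\prob[S_\ell\le-a]=\prob[H\le j-1]$, where $H$ is the number of heads before the $k$th tail in fair coin tossing.

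The probabilities $P_h=\prob[H=h]=\binom{k+h-1}{h}2^{-k-h}$ satisfy $(k-h)P_h=2(h+1)P_{h+1}-2hP_h$. Therefore
\[
\sum_{j=1}^k\prob[H\le j-1]=\sum_{h<k}(k-h)P_h=2kP_k=k\binom{2k}{k}4^{-k}.
\]
Since $q_1=1$, we may remove the term $j=1$, which equals $2^{-k}$. This gives
\[
\frac1k\sum_{j\le k}(1-q_j)\le\binom{2k}{k}4^{-k}-\frac{2^{-k}}k .
\]
The right side equals $0$, $1/4$ and $13/48$ for $k=1,2,3$. For $k\ge4$ it is at most $\binom84/4^4=35/128$. All of these numbers are below $7/25$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ind}]
A bold agent keeps her bid. A timid agent uses the $\kappa$-raise with $\kappa=0.62$ with probability $4/5$, and bids $w_i$ with probability $1/5$. Fix a layer $k$, and define
\[
C_i=\big(p_i-\tfrac15b_i\big)\one\{i\in W\}+
\begin{cases}
u_i^k(\bids)&\text{if $i$ is bold},\\
\frac45\bar u_i+\frac{18}{125}v_i\one\{i\in O\}&\text{if $i$ is timid}.
\end{cases}
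\]
We have $\sum_{j\le k}\tilde v_{(j)}\ge\sum_{i\in O}\tilde v_i$ and $\sum_{j\le k}b_{(j)}=\sum_{i\in W}b_i$. So by Lemma~\ref{lem:sample}, the left side of \eqref{eq:prop} is at least $\E\sum_iC_i-k\eps/5$. We claim that
\begin{equation}\label{eq:credit}
C_i\ge\tfrac{16}{25}v_i\one\{i\in O\}+\tfrac45x\big(\one\{i\in W\}-\one\{i\in O\}\big).
\end{equation}
Summing \eqref{eq:credit} over $i$ gives $\sum_iC_i\ge\frac{16}{25}\OPT^k$. The theorem then follows as in Lemma~\ref{lem:reduce}, on letting $\eps\to0$. The claim is trivial for $i\notin W\cup O$, and four cases remain.

\emph{Bold, $i\in W$.} Here $C_i=v_i-\frac15b_i\ge\frac45v_i\ge\max\{\frac{16}{25}v_i,\frac45x\}$.

\emph{Bold, $i\in O\setminus W$.} Here $x\ge b_i\ge\frac45v_i$, so $C_i=0\ge\frac{16}{25}v_i-\frac45x$.

\emph{Timid, $i\in O\setminus W$.} By Lemma~\ref{lem:raise}, $C_i\ge\frac45(\kappa v_i-x)+\frac{18}{125}v_i=\frac{16}{25}v_i-\frac45x$.

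\emph{Timid, $i\in W$.} Let $s=b_i/v_i<4/5$. By Lemma~\ref{lem:raise},
\[
C_i\ge\tfrac45v_i\big(1-h_\kappa(s)-s/4\big)+\tfrac{18}{125}v_i\one\{i\in O\}.
\]
So it suffices to show that $1-h_\kappa(s)-s/4\ge\max\{\kappa,s\}$. On $[0,\kappa]$, the function $h_\kappa(s)+s/4$ has derivative $\frac14-\frac s{1-s}$. Its maximum is at $s=1/5$, where it equals $\ln(0.8/0.38)-0.37<0.375<1-\kappa$. On $[\kappa,4/5]$ we have $h_\kappa(s)=0$ and $1-s/4\ge s$. This proves \eqref{eq:credit}.
\end{proof}

For independent values, the Bayesian Price of Anarchy therefore lies between $1.259$ and $1.5625$. We have no reason to believe that the upper end is tight, and the exact value remains open.

\end{document}
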